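# A Study of the Periodic Windows of the Mixed Tent–Logistic Map

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this article we study the continuous map whose left half is a tent map and whose right half is a logistic map. We prove that it has an attracting periodic orbit for an open and dense set of parameters, so it has no interval of robust chaos. The same holds when the two halves are power laws with any real exponents $\ell_1,\ell_2\ge1$, the only exception being the tent map. To our knowledge, this was previously known only for equal exponents. The proof rests on an inequality between the velocities of two points of an orbit.

## 1 The Mathematical Setup

The logistic map $L_r(x)=rx(1-x)$ and the tent map $T_r(x)=r\min\{x,1-x\}$ are chaotic in different ways. The periodic windows of the first are dense [3, 7]. The second has no attracting periodic orbit for $1<r\le2$, and is the basic example of robust chaos [1, 13].

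Biswas, Seth and Bor [2] joined the two at a border $\alpha$. Their Reduced Mixed Map (RMM) equals $T_r$ on $[0,\alpha]$ and $L_{2r}$ on $(\alpha,1]$. They classified its fixed points and observed periodic windows numerically. The RMM is continuous for $\alpha=0,\frac12,1$, and these three cases belong to the family

$$
M_r(x)=\begin{cases}\frac r2\left(1-|2x-1|^{\ell_1}\right),&0\le x\le\frac12,\\[2pt] \frac r2\left(1-|2x-1|^{\ell_2}\right),&\frac12\le x\le1,\end{cases}\qquad 0\le r\le2. \tag{1}
$$

The mixed case $\alpha=\frac12$ is $(\ell_1,\ell_2)=(1,2)$.

By a *cycle* we mean a periodic orbit that avoids the turning point. It is attracting, neutral or repelling according as its multiplier has modulus less than, equal to or greater than $1$. Let $\mathcal H$ be the set of $r$ for which $M_r$ has an attracting cycle.

**Theorem 1.** *Let $\ell_1,\ell_2\ge1$ be real numbers, not both equal to $1$. Then $\mathcal H$ is open and dense in $[0,2]$. In particular, the RMM with $\alpha=\frac12$ has a periodic window in every parameter interval.*

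By the standard arguments of Singer [11] and Mañé [8], the maps with $r\in\mathcal H$ are hyperbolic. Theorem 1 is therefore density of hyperbolicity for the family (1).

The logistic case is due to Graczyk and Świątek [3] and Lyubich [7]. Kozlovski, Shen and van Strien [4] proved density in spaces of polynomials and of smooth maps. Smania [12] recently proved Theorem 1 for all real $\ell_1=\ell_2>1$.

Less is known for unequal exponents. Kozlovski and van Strien [5] studied period doubling in (1) with $\ell_1=1$ and showed that the usual real bounds fail. Levin, Shen and van Strien [6] proved transversality for large exponents and restricted combinatorics. Olivares-Vinales and Shen [10] excluded wandering intervals.

We take the overall plan from [12]. One sums inverse derivatives until an orbit first falls below its starting point, differentiates the sum in space, and derives a speed of order $s^{1-\eta}$ for points at distance $s$ from the critical value. The central step of [12] is a convexity theorem for return branches of symmetric maps. We replace it by Lemma 3, which needs no symmetry, and use no result of [12].

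**Coordinates.** The set $\mathcal H$ is open by the implicit function theorem. For $r<1$, all orbits enter the increasing concave branch, which has an attracting fixed point unless $r\ell_1=1$. We therefore take $1<r\le2$.

The coordinate $z=1-2x/r$ turns $M_r$ on its image $[0,r/2]$ into

$$
f(z)=|r(z-a)|^{\ell},\qquad z\in[0,1],\qquad a=1-\tfrac1r\le\tfrac12,
$$

where $\ell=\ell_2$ for $z<a$ and $\ell=\ell_1$ for $z>a$. Thus $f(a)=0$, and $1$ is a repelling fixed point. Primes denote derivatives in space. Put

$$
\Psi_n(z)=\sum_{j=0}^{n-1}\frac{1-f^j(z)}{(f^j)'(z)},\qquad W_n=-\Psi_n',\qquad N_n=\frac{(f^n)''}{((f^n)')^2}.
$$

Where $f^{n-1}$ is a local diffeomorphism, let $H=\pm r(f^{n-1}-a)$, with the sign chosen so that $H'>0$. Then $f^n=|H|^{\ell_\pm}$ where $\pm H\ge0$, and $(\ell_-,\ell_+)$ is an ordering of $\ell_1,\ell_2$. Since $r\partial_rf=-(1-z)f'$, the chain rule gives

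$$
r\,\partial_rf^n=-(f^n)'\,\Psi_n,\qquad r\,\partial_rH=-H'\,\Psi_n. \tag{2}
$$

Write $V=\lim\Psi_n$ when the limit exists. A point $p$ of a repelling cycle, with $f^n(p)=p$, moves with velocity

$$
r\frac{dp}{dr}=\frac{\Psi_n(p)}{1-1/(f^n)'(p)}=V(p). \tag{3}
$$

**Two standard tools.** The inverse branches $y\mapsto a\pm y^{1/\ell}/r$ have nonnegative Schwarzian derivative, as do their compositions. For any diffeomorphism $g$ with nonnegative Schwarzian, $|g'|^{-1/2}$ is concave, and hence $|g'|$ is convex. Bounding $|g'|^{-1/2}$ by its tangent at $y$ and integrating gives

$$
\frac{|g'(y)|\,|x-y|}{|g(x)-g(y)|}\le1+\frac N2(x-y),\qquad N=-\frac{g''(y)}{g'(y)}. \tag{4}
$$

If $g$ inverts $f^n$, then $N=N_n(g(y))$. Concavity and positivity also give, for $x_1$ between $x_0$ and $x_2$,

$$
|g'(x_0)|\ge\left(\frac{x_2-x_1}{x_2-x_0}\right)^2|g'(x_1)|. \tag{5}
$$

For $s>0$, let $X_s$ be the compact set of points whose whole orbit lies in $[s,1]$. It stays away from $a$, so we may smooth $f$ near $a$ and apply Mañé's theorem [8], [9, Theorem III.5.1]:

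- **(M1)** All cycles in $X_s$ of sufficiently large period are repelling.
- **(M2)** If all cycles in $X_s$ are repelling, then $|(f^n)'|\ge C\lambda^n$ on $X_s$ for some $C>0$ and $\lambda>1$.

## 2 Location and Stability of the Lowest Periodic Points

Let
$$
K=\{s\in[0,1]: f^j(s)\ge s\text{ for all }j\ge0\}.
$$
This closed set contains $0$, $1$ and the lowest point of every cycle. We call the components of its complement *gaps*. A gap $(p,q)$ is *regular* if $p>0$ and $p$ lies on a repelling cycle.

**Lemma 1.** *Each gap $Z=(p,q)$ has an order $d\ge1$ such that $F=f^d$ has the following properties.*

*(i) $F$ fixes $p$ and $q$, and $F(z)<z$ on $Z$. For $z\in Z$ and $0<j<d$, the point $f^j(z)$ lies above $q$, in a gap of smaller order. In particular, $p$ has least period $d$, and $\Psi_d$ is analytic on $[p,q]$.*

*(ii) If $Z$ is regular, $F$ decreases from $p$ to $0$ on an interval $[p,\zeta]$ and increases from $0$ to $q$ on $[\zeta,q]$. Its two inverse branches extend to $[0,q]$ as $g_\pm(y)=\Phi(\pm y^{1/\ell_\pm})$, where $\Phi$ is an increasing diffeomorphism with nonnegative Schwarzian.*

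*(iii) If $Z$ is regular and $r\notin\mathcal H$, then $g_-(g_-(y))\ge y$ for $0<y<p$.*

*Proof.* (i) Take $z\notin K$, and let $d$ be the first time with $f^d(z)<z$. Then $f^j(z)>z$ for $0<j<d$. Consider the largest open interval around $z$ on which these strict inequalities hold. At an endpoint $e$ they hold weakly, and $f^j(e)=e$ for some $0<j\le d$. This is also true when $e$ is $0$ or $1$. If $j<d$, then $f^d(e)=f^{d-j}(e)\ge e$. In all cases $f^d(e)=e$ and $e\in K$, so the interval is the gap containing $z$.

For $0<j<d$, the point $f^j(z)$ falls below itself within $d-j$ steps, so it lies in a gap of smaller order. As it exceeds $z$, it exceeds $q$.

(ii) By (i), $f^{d-1}$ is a diffeomorphism on $[p,q]$. If $F$ were monotone there, we would have $0<F'(p)\le1$. Hence $f^{d-1}(\zeta)=a$ for some $\zeta\in Z$.

Pull $[0,q)$ back by both inverse branches at the first step, and then along the orbit of $\zeta$. For $0<j<d$, the interval obtained around $f^j(\zeta)$ cannot contain $q$, because $q\in K$. It therefore lies above $q$, and the next inverse branch is smooth on its closure. This defines $\Phi$ as an extension of $H^{-1}$, possibly taking negative values.

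(iii) Write $g=g_-$ and suppose $g^2(y)<y$. Since $|g'(p)|<1$, the map $g^2$ has a fixed point $x\in(y,p)$. On $[x,g(x)]$, the convex function $(g^2)'$ has mean $1$, has equal values at the ends, and is less than $1$ at $p$. Hence $(g^2)'(x)>1$. Then $x$ lies on an attracting cycle of $f$, a contradiction. ∎

The only gap of order $1$ is $(p_1,1)$, where $p_1<a$ is the fixed point of the decreasing branch.

For $z$ in a gap $(p,q)$ of order $d$, with $F(z)>0$, we abbreviate

$$
y=F(z),\quad \mu=1/|F'(z)|,\quad \Psi=\Psi_d(z),\quad W=W_d(z),\quad N=N_d(z).
$$

We measure the nonlinearity of $F$ by
$$
G(z)=\max\left\{yN,\ -\tfrac12(q-y)N\right\}\ge0 .
$$

**Lemma 2.** *There is $\eta\in(0,\frac12]$, depending only on $\ell_1,\ell_2$, such that every regular gap satisfies*
$$
\int_Z\min\{G,1\}\,dz\ge2\eta|Z|.
$$

*Proof.* The right side of (4) is nonnegative at $x=0$ and at $x=q$, so $G\le2$.

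Put $Y_-=p$ and $Y_+=q$. Let $\varphi_\pm=|g_\pm'|$ on $(0,Y_\pm]$, and define
$$
m_\pm=\inf\varphi_\pm,\qquad L_\pm=\int_0^{Y_\pm}\varphi_\pm\,dy,\qquad A_\pm=L_\pm-m_\pm Y_\pm\ge0 .
$$
Then $|Z|=L_-+L_+$. Each $\varphi_\pm$ is convex, and $N\varphi_\pm=-\varphi_\pm'$. Integrating separately where it decreases and where it increases, we obtain
$$
\int_ZG\,dz=\sum_\pm\int_0^{Y_\pm}\max\left\{-y\varphi_\pm',\ \tfrac12(q-y)\varphi_\pm'\right\}dy\ge\tfrac12(A_-+A_+).
$$
It remains to bound $|Z|$ by a constant multiple of $A_-+A_+$.

First consider a side with exponent $\ell>1$, and drop its subscript. Put $X=Y^{1/\ell}$. We have $\Phi'(\pm x)\ge m\ell x^{\ell-1}$ on $[0,X]$. For $0\le x\le X/2$, inequality (5) also gives $\Phi'(\pm x)\ge\frac14m\ell(X/2)^{\ell-1}$. Therefore
$$
A=\int_0^X\left(\Phi'(\pm x)-m\ell x^{\ell-1}\right)dx\ge mY\ell\int_0^{1/2}\max\{2^{-\ell-1}-t^{\ell-1},0\}\,dt .
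$$
The last integral is positive, so $L=A+mY\le C_\ell A$. This proves the lemma when both exponents exceed $1$.

Now suppose one side has exponent $1$, and denote its data by $m_0,Y_0,A_0$. Keep $\ell,X,L,A$ for the other side. Note that $m_0\le\Phi'(0)$. Fix $\theta\in(0,\frac12]$ with $16\ell\theta^{\ell-1}\le1$.

If $X\ge\theta Y_0$, then (5) gives $\Phi'\ge m_0/4$ on the nonlinear side within distance $\theta Y_0$ of $0$. Thus $m_0Y_0\le4L/\theta$.

If $X<\theta Y_0$, the linear side is the $+$ side, because $q^{1/\ell}>p$. Hence $Y_0=q$ and $p\le X<\theta q$. Since $p$ is repelling, $\Phi'(-X)<\ell X^{\ell-1}\le\frac1{16}$. Then (5) gives $m_0\le\frac14$, so $m_0Y_0\le q/4\le|Z|/2$.

In both cases
$$
|Z|=L+A_0+m_0Y_0\le(1+4/\theta)C_\ell A+A_0+|Z|/2 ,
$$
which gives the required bound. ∎

## 3 Motion of the Periodic Orbits

Throughout this section $r\notin\mathcal H$.

Let $b>0$ and $c\ge0$. A point $z$ of a regular gap, with $y\ge b$, will be called *$(b,c)$-good* if

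$$
W\ge1,\qquad W+cN\ge1, \tag{6}
$$

and

$$
\Psi\ge\begin{cases}c\,(1+\min\{\mu,1\})&\text{if }F'(z)<0,\\ c\,(1-\mu)-\frac12(z-b)&\text{if }F'(z)>0.\end{cases} \tag{7}
$$

Consider an orbit $z_0,\dots,z_n$ with $z_n=b$ and $z_i\ge b$ for $0<i<n$. If the last point is given velocity $c$, then $z_i$ has velocity $v_i$, whose spatial derivative is $-w_i$, where
$$
v_i=\Psi_{n-i}(z_i)+\frac{c}{(f^{n-i})'(z_i)},\qquad w_i=W_{n-i}(z_i)+cN_{n-i}(z_i).
$$
Thus $v_n=c$ and $w_n=0$. Put $U_i=v_i/z_i$ for $i\ge1$. If $\ell$ is the exponent at $z_i$, the chain rule gives

$$
v_i=1-z_i+\frac{z_i-a}{\ell}\,U_{i+1},\qquad w_i=1+w_{i+1}+\left(1-\frac1\ell\right)U_{i+1}. \tag{8}
$$

**Lemma 3.** *Suppose that for each $0<i<n$, either $z_i$ is $(b,c)$-good, or $z_i=b$ and $v_i\ge c$. Then $W_n(z_0)+cN_n(z_0)\ge1$.*

*Proof.* We prove the following by downward induction on $i=n,\dots,1$.

- **(A)** $w_i\ge1$ if $i<n$.
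- **(B)** $(z_i-b)w_i+2(v_i-c)\ge0$.
- **(C)** For every $j>i$ with $z_j\ne z_i$,
$$
E_{ij}:=w_i+w_j+2\,\frac{v_i-v_j}{z_i-z_j}\ge0 .
$$

The quantity $E_{ij}$ is the rate of decrease of the logarithm of the infinitesimal cross-ratio $dz_i\,dz_j/(z_i-z_j)^2$.

The case $i=n$ is immediate. Assume the assertions for all indices $k>i$. They imply $w_k\ge0$ and $w_k+2U_k\ge0$, so

$$
w_k+tU_k\ge0\qquad(0\le t\le2,\ k>i). \tag{9}
$$

Equations (8) and (9) give (A) at $i$. The same deduction at $i=0$ will prove the lemma.

*Proof of (C) for $j<n$.* Suppose first that $z_i$ and $z_j$ lie on opposite sides of $a$. Put $u_k=U_{k+1}/\ell$, where $\ell$ is the exponent at $z_k$. By (8), the difference quotient in $E_{ij}$ equals $-1$ plus a convex combination of $u_i$ and $u_j$. For $k=i,j$ we have $w_k\ge1$ and
$$
w_k+2u_k=1+w_{k+1}+(1+1/\ell)U_{k+1}\ge1 .
$$
Hence $E_{ij}\ge w_i+w_j-2+2\min\{u_i,u_j\}\ge0$.

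Suppose next that they lie on the same side, with exponent $\ell$. Write $(z_i-a)/(z_j-a)=e^{2t}$, where $t\ne0$, and put
$$
\Sigma=w_{i+1}+U_{i+1}+w_{j+1}+U_{j+1},\qquad \Delta=U_{i+1}-U_{j+1}.
$$
By (9), $\Sigma\ge0$. Using (8) and $z_{i+1}/z_{j+1}=e^{2\ell t}$, we find
$$
E_{ij}=\Sigma+\frac{\coth t}{\ell}\,\Delta,\qquad E_{i+1,j+1}=\Sigma+\coth(\ell t)\,\Delta .
$$
Since $t\coth t$ increases with $|t|$, the ratio $\coth t/(\ell\coth\ell t)$ lies in $(0,1]$. Thus $E_{ij}$ is a convex combination of $\Sigma$ and $E_{i+1,j+1}$, and is nonnegative.

*Proof of (B).* If $z_i=b$, this is a hypothesis. Otherwise $z=z_i$ is good. Let $d$ be the order of its gap and $j=i+d\le n$. Then $y=z_j$, and

$$
v_i=\Psi+\frac{v_j}{F'(z)},\qquad w_i=W+w_j+Nv_j. \tag{10}
$$

*Case 1: $F'(z)>0$.* Put $e=v_j-c$. By (7) and (10),
$$
2(v_i-c)\ge-(z-b)+2\mu e .
$$
If $e\ge0$, then (B) follows from (A).

If $e<0$, then (B) at $j$ forces $y>b$. The point $g_+(b)$ lies in the gap, so $g_+(b)>b$. Inequality (4) with $x=b$ then gives
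$$
N+\frac{2\mu}{z-b}\le\frac2{y-b}.
$$
Also $w_i\ge1+w_j+Ne$, by (6) and (10). Consequently
$$
(z-b)w_i+2(v_i-c)\ge(z-b)\left(w_j+\frac{2e}{y-b}\right),
$$
which is nonnegative by (B) at $j$.

*Case 2: $F'(z)<0$.* Let $c'=c$ if $\mu\le1$, and $c'=0$ otherwise. Put $e=v_j-c'$ and $h=z-y$. If $e\le0$, then $v_i\ge\Psi-\mu c'\ge c$, and (B) follows.

Assume $e>0$. Lemma 1(iii) gives $g_-(z)\ge y$, so (4) with $x=z$ gives $hN\ge2(\mu-1)$. By (6) and (10),

$$
hw_i\ge hw_j+2(\mu-1)e. \tag{11}
$$

If $j=n$, then $\mu>1$, $e=c$ and $w_j=0$. In this case $hw_i+2v_i\ge2\Psi-2c\ge2c$.

If $j<n$, we have already proved $E_{ij}\ge0$, which reads
$$
h(w_i+w_j)+2(v_i-v_j)\ge0 .
$$
Combining it with (11) yields $hw_i+v_i\ge c'+\mu e$. Adding $v_i=\Psi-\mu c'-\mu e$ and using (7), we obtain
$$
hw_i+2v_i\ge\Psi+c'(1-\mu)\ge2c .
$$
Since $z-b\ge h$ and $w_i\ge0$, (B) follows in both situations.

Finally, (C) for $j=n$ is exactly (B). This closes the induction. ∎

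The next lemma carries a lower bound for $V$ from the right end of a gap to its left end. For $0<\varepsilon\le\frac14$ define
$$
\Gamma(s,b)=\tfrac\varepsilon2\,s^{-\eta}(s+b).
$$
This increases with $b$. Because $\eta\le\frac12$, it also increases with $s$ for $s\ge b$.

**Lemma 4.** *Let $s_0\in K\cap(0,p_1]$. Suppose all cycles in $X_{s_0}$ are repelling and $V(s)\ge\varepsilon s^{1-\eta}$ on $K\cap[s_0,p_1]$. Then every gap $Z=(p,q)$ with $q\ge s_0$ has the following properties.*

*(i) $W+cN\ge1$ whenever $z\in Z$, $y>0$ and $0\le c\le\Gamma(q,y)$. Moreover $\Psi_d>0$ on $[p,q)$.*

*(ii) If $Z$ is regular, then $z\in Z$ is $(b,c)$-good whenever $0<b\le\min\{p,y\}$ and $0\le c\le\Gamma(p,b)$.*

*(iii) If $Z$ is regular and $q\le p_1$, then $V(p)\ge\varepsilon p^{1-\eta}$.*

*Proof.* We use induction on the order $d$.

For $d=1$ we have $\Psi=1-z$, $W=1$ and $N\ge0$, which gives (i) and (6). In (ii) we have $c\le\frac14$ and $b\le\frac12$. On the decreasing branch $\Psi\ge\frac12\ge2c$. On the increasing branch $\Psi+\frac12(z-b)\ge\frac14\ge c$. This proves (7).

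Let $d\ge2$, so that $q\le p_1$. Take $z$ and $c$ as in (i). By Lemma 1, each intermediate point of the orbit from $z$ to $y$ lies in a gap $(p',q')$ of smaller order with $p'\ge q$. That gap is regular, and $c\le\Gamma(q,y)\le\Gamma(p',y)$. By induction the point is $(y,c)$-good, so Lemma 3 gives $W+cN\ge1$.

Taking $c=0$ shows that $\Psi_d$ decreases on $Z$. Since $F'(q)>1$, we have $\Psi_d(q)=(1-1/F'(q))V(q)>0$. This proves (i).

Now let $Z$ be regular and put $\kappa=\varepsilon q^{-\eta}$. Apply (i) with $c=0$ where $N\ge0$, and with $c=\kappa(q+y)/2$ where $N<0$. This gives
$$
W+\kappa yN\ge\kappa G .
$$
The function $\Psi_d-\kappa(z-F/F')$ extends continuously across $\zeta$ and has derivative $-(W+\kappa yN)$. Its value at $q$ is $(1-1/F'(q))(V(q)-\kappa q)\ge0$. Therefore

$$
\Psi\ge\kappa\left(R(z)-\frac{y}{F'(z)}\right),\qquad R(z)=z+\int_z^qG. \tag{12}
$$

Lemma 2 gives $R(z)\ge p+2\eta|Z|$ on $[p,q]$. Also $(q/p)^\eta\le1+\eta|Z|/p$. Together these imply

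$$
\kappa\,(R(z)+t)\ge\varepsilon p^{-\eta}(p+t)\qquad(0\le t\le p). \tag{13}
$$

Take $b$ and $c$ as in (ii). Then (6) follows from (i), because $\Gamma(p,b)\le\Gamma(q,y)$. We check (7) on each branch.

If $F'(z)<0$, put $\gamma=\min\{\mu,1\}$. By (12) and (13),
$$
\Psi\ge\varepsilon p^{-\eta}(p+b\gamma)\ge\Gamma(p,b)(1+\gamma),
$$
where the last step uses $(p-b)(1-\gamma)\ge0$.

If $F'(z)>0$ and $\mu\le1$, then $y\le R(z)$ gives
$$
\Psi\ge(1-\mu)\kappa R(z)\ge(1-\mu)\varepsilon p^{1-\eta}\ge(1-\mu)c .
$$
If $F'(z)>0$ and $\mu>1$, then $\Psi>0$ suffices. This proves (ii).

Finally, at $z=p$ we have $y=p$ and $\mu<1$. Equations (3), (12) and (13) give $(1+\mu)V(p)\ge\varepsilon p^{-\eta}(p+p\mu)$, which is (iii). ∎

Since $K$ may contain Cantor sets, we must also rule out a loss that occurs across no single gap.

**Theorem 2.** *Let $r\in(1,2]\setminus\mathcal H$ and $s\in K\cap(0,p_1]$. If all cycles in $X_s$ are repelling, then*
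$$
V(s)\ge\tfrac14\,s^{1-\eta}.
$$

*Proof.* By (M2), the series $V$ converges uniformly on $X_s$. We first show that the function $h(z)=V(z)/z^{1-\eta}$ maps $X_s$ onto a set of measure zero.

Fix a small $\rho>0$. For distinct $z,z'\in X_s$, let $m$ be the first time their orbits are at least $\rho$ apart. Uniform expansion gives $m=O(1+|\log|z-z'||)$. It also shows that $f^m$ is a diffeomorphism of bounded distortion on $[z,z']$, with
$$
\frac{(f^j)'(z)}{(f^j)'(z')}=1+O(|f^j(z)-f^j(z')|)\qquad(j\le m).
$$
So corresponding terms among the first $m$ in $V(z)$ and $V(z')$ differ by $O(|z-z'|)$, and both tails are $O(|z-z'|)$. Thus $h$ is Hölder on $X_s$ with every exponent less than $1$.

By expansion, $X_s$ contains no interval. Hence every interval of length at least $\rho$ contains a subinterval of definite length that misses $X_s$. Pulling back by $f^m$, we find that a subinterval of definite proportion in $[z,z']$ misses $X_s$. So $X_s$ is uniformly porous and has Hausdorff dimension less than $1$. It follows that $h(X_s)$ has measure zero.

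By (3), $h(p_1)\ge V(p_1)\ge(1-p_1)/2\ge\frac14$. Suppose $h(s)<\frac14$. Choose $\varepsilon\notin h(X_s)$ with $\max\{0,h(s)\}<\varepsilon<\frac14$. Let $p$ be the largest point of $K\cap[s,p_1]$ with $h(p)\le\varepsilon$.

Then $h(p)<\varepsilon$ and $p<p_1$. By continuity, $p$ is the left end of a gap $(p,q)$. This gap is regular, and $h>\varepsilon$ on $K\cap[q,p_1]$. Lemma 4(iii), with $s_0=q$, gives $h(p)\ge\varepsilon$, a contradiction. ∎

By Theorem 2, the hypothesis on $V$ in Lemma 4 holds automatically.

## 4 Density of the Periodic Windows

We now prove Theorem 1. Suppose a nonempty open interval $I\subset(1,2)$ misses $\mathcal H$.

**Step 1. For $r\in I$, every cycle is repelling.**

Suppose there is a neutral cycle. No iterate of $f$ is the identity on an interval, since each of its branches has either negative Schwarzian or constant slope of modulus greater than $1$. By analyticity and (M1), each $X_s$ contains only finitely many neutral cycles. Choose the neutral cycle whose lowest point $p$ is largest. Let $n$ be its period, and put $F=f^n$.

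Every other point of this cycle lies in a gap whose left end exceeds $p$, by Lemma 1(i). Lemma 4(ii) shows that these points are $(p,0)$-good. If $p$ is the left end of a gap, Lemma 4(i) gives $\Psi_n(p)>0$; for $p=p_1$ this is immediate.

*Suppose $F'(p)=-1$.* Then $p$ is the left end of a gap. Apply Lemma 3 to two turns of the cycle, with $b=p$ and $c=0$. At the middle point $v_n=\Psi_n(p)>0$, so the hypotheses hold and $W_{2n}(p)\ge1$.

The cycle continues analytically in $r$, with multiplier $\lambda(r)$. Since $(F^2)''(p)=0$, equation (2) gives
$$
r\frac{d}{dr}\lambda^2=W_{2n}(p)\ge1 .
$$
The cycle is therefore attracting for slightly smaller $r$, a contradiction.

*Suppose $F'(p)=1$.* We claim that $\Psi_n(p)\ne0$. Otherwise $p$ is not the left end of a gap, so $K$ accumulates at $p$ from the right. Analyticity then gives $F(z)>z$ and $F'(z)>1$ just to the right of $p$. Lemma 3 gives $W_n(p)\ge1$, so $\Psi_n(z)\le-\frac12(z-p)$ there.

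Take $s_0\in K$ slightly above $p$, and let $s_k\downarrow p$ be its successive local preimages under $F$. They belong to $K$, and $V(s_k)>0$ by Theorem 2. But
$$
V(s_{k+1})=\Psi_n(s_{k+1})+\frac{V(s_k)}{F'(s_{k+1})}\le V(s_k)-\tfrac12(s_{k+1}-p).
$$
Since $s_k-s_{k+1}=O((s_k-p)^2)$, the sum $\sum(s_k-p)$ diverges. This contradicts positivity and proves the claim.

By (2), the fixed points of $F$ near $p$ now form an analytic curve $r=r(z)$ with $r'(p)=0$. Along it the multiplier satisfies $\lambda'(p)=F''(p)$. If $F''(p)=0$, then $r''(p)=0$ and $\lambda''(p)=F'''(p)$. In that case $F'''(p)$ equals the Schwarzian of $F$ at $p$, which is negative because a neutral cycle must visit a nonlinear branch. Either way, $0<\lambda<1$ at some points arbitrarily near $p$. This contradicts the choice of $I$.

**Step 2. For $r\in I$, there are cycles whose lowest points are arbitrarily close to $0$.**

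Suppose $(0,q)$ is a gap, of order $d$, and put $F=f^d$. Then $H(0)=0$, and $\Psi_d(0)>0$ by Lemma 4(i). Fix $x\in(0,q)$. By (2), for slightly smaller $r$ we have $H(0)>0$, while still $F(x)<x$. Now $F$ is increasing on $[0,x]$ and $F(0)>0$. Its smallest fixed point lies on a cycle with multiplier in $(0,1]$, contrary to Step 1.

Thus $K$ accumulates at $0$. It contains no interval, by (M2), so there are gaps arbitrarily close to $0$. Their endpoints are the required points.

**Step 3. For $r\in I$, no iterate of $f$ maps an interval $[0,x]$ monotonically into itself.**

Suppose $f^k$ did so. By Step 2, the increasing map $f^{2k}$ would have two repelling fixed points in $(0,x)$. Between them it would have a fixed point with multiplier at most $1$. The orbit of that point avoids $a$ by monotonicity, which contradicts Step 1.

**Step 4. A low cycle must collide with the turning point.**

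Fix $r_1\in I$ and a cycle with very small lowest point $p(r_1)$. Continue it as $r$ decreases. By Step 1 and the implicit function theorem, it continues within $I$, with its points distinct, as long as $p(r)$ stays away from $0$. Equation (3) and Theorem 2 give
$$
\frac{d}{dr}\,p(r)^\eta\ge\frac{\eta}{4r}\ge\frac\eta8 .
$$
If $p(r_1)$ was chosen small enough, there is therefore $r_0\in I$ with $p(r)\to0$ as $r\downarrow r_0$.

At $r_0$ the point $0$ is periodic. Let $n$ be its least period, which divides the period of our cycle. Near $(r,z)=(r_0,0)$ we have $F=f^n=|H|^{\ell_\pm}$, with $H'$ bounded between two positive constants. Take $r>r_0$ close to $r_0$. The whole $F$-orbit of $p(r)$ then lies near $0$. There are three cases.

1. *$H(0)\ge0$.* Then $F$ is increasing near $0$. It fixes $p(r)$ and maps $[0,p(r)]$ monotonically into itself.

2. *$H$ has a small zero $\xi>0$, and $F(0)\le\xi$.* Then $F$ maps $[0,\xi]$ monotonically into itself.

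3. *$H$ has a small zero $\xi>0$, and $\sigma=F(0)-\xi>0$.* Since $F(0)=O(\xi^{\ell_-})$, this forces $\ell_-=1$, and hence $\ell_+>1$. Put $x=F^2(0)>0$. Then $\sigma=O(\xi)$ and $x=O(\sigma^{\ell_+})=o(\sigma)$. So $x<\xi$, and $F$ maps $[0,x]$ into $(\xi,F(0)]$. Therefore $F^2$ maps $[0,x]$ monotonically into itself.

Each case contradicts Step 3. Hence every open interval meets $\mathcal H$, and Theorem 1 is proved. ∎

## 5 Conclusion

We have shown that the tent map is the only member of the family (1) with an interval of robust chaos. In particular, the periodic windows observed in [2] for $\alpha=\frac12$ are dense. Table 1 summarizes the cases.

| Exponents | Map | Periodic windows in $1<r\le2$ |
|---|---|---|
| $(1,1)$ | Tent map, $\alpha=1$ | None |
| $(2,2)$ | Logistic map, $\alpha=0$ | Dense [3, 7] |
| $\ell_1=\ell_2>1$ | Symmetric power law | Dense [12] |
| $(1,2)$ | RMM, $\alpha=\frac12$ | Dense (Theorem 1) |
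| Any $\ell_1\ne\ell_2$ | Asymmetric power law | Dense (Theorem 1) |

*Table 1: Periodic windows of the family (1).*

The discontinuous members of the RMM are not covered, and some of them behave differently. For $\alpha\ge\frac23$, the slope on the logistic piece exceeds $2r/3$ in modulus, so it is expanding when $r\ge\frac32$. For $r<\frac32$, a cycle can visit that piece only if $r>\frac43$. It then moves to the tent piece, and the two slopes have product greater than $2r^2/3>1$ in modulus. So there is no attracting cycle for $\alpha\ge\frac23$ and $1<r\le2$. Whether the windows remain dense for $0<\alpha<\frac12$ is left open.
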